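\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\G{\mathcal{G}}
\def\Ub{\overline{U}}
\def\rr{\mathbf{r}}
\def\qq{\mathsf{q}}
\def\vv{\mathsf{v}}
\def\R{\mathbb{R}}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem*{Rough}{Main results}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Multi-dimensional rarefaction waves up to the vacuum]{On multi-dimensional rarefaction waves: energy estimates for general systems and the sharp range up to the vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

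\begin{abstract}
We prove energy estimates without loss of derivatives for centered rarefaction waves in every dimension $d\geqslant2$, in $H^s$ for every integer $s>\frac d2+1$. They hold for the extreme genuinely nonlinear families of any symmetrizable hyperbolic system, for curved initial surfaces and for waves of any strength. For the full Euler equations of an ideal gas with $1<\gamma<3$ they are uniform up to the vacuum. We deduce that any smooth body of gas, with density positive up to its boundary, expands into vacuum through a rarefaction wave. The range of $\gamma$ is sharp: the statement fails for every $\gamma\geqslant3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If the wall confining a gas is suddenly removed, the jump in density does not survive. A fan of sound waves opens from the position of the wall. Its head travels into the gas and its tail is the boundary of the vacuum. This is the strongest possible centered rarefaction wave. In one space dimension the fan is given by a formula. In higher dimensions it must be controlled by energy estimates, in a region which collapses at $t=0$, whose boundary is characteristic, and in which the sound speed may tend to zero.

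We consider, in dimension $d\geqslant 2$, a system with smooth coefficients
\begin{equation}\label{system}
\partial_tU+\sum_{i=1}^dA^i(U)\partial_iU=0
\end{equation}
which is symmetrizable: there is a smooth positive definite symmetric matrix $H(U)$ such that all the $HA^i$ are symmetric. The main example is the ideal gas with density $\rho$, velocity $v$, normalized entropy $S$ and pressure $p=\gamma^{-1}\rho^\gamma e^{2\gamma S}$, $\gamma>1$. Let $c=\sqrt{\gamma p/\rho}$ be the sound speed, and put
\[
\mu=\frac{\gamma-1}{2},\qquad\theta=\frac{\mu}{1+\mu}=\frac{\gamma-1}{\gamma+1},\qquad q=\frac{c\,e^{-S}}{\mu},\qquad D=\partial_t+v\cdot\nabla .
\]
In these variables (cf.\ \cite{MUK}) the Euler equations read
\begin{equation}\label{Euler}
Dq+\mu q\,\nabla\cdot v=0,\qquad Dv+\mu qe^{2S}\nabla q=0,\qquad DS=0.
\end{equation}

\subsection{The one dimensional picture}
Let a constant state $(c_0,v_0)$ occupy $x>0$, with vacuum on $x<0$. The solution in the fan is
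\[
c=\theta\Big(\frac xt-v_*\Big),\qquad v=v_*+\frac c\mu,\qquad v_*=v_0-\frac{c_0}{\mu},\qquad v_*\leqslant\frac xt\leqslant v_0+c_0 .
\]
The front $x=v_*t$ is the vacuum boundary, and weaker waves are obtained by truncating the fan. Along the characteristics of speed $v-c$, which cross the fan, $ct^{2\theta}$ is constant. So a disturbance which enters through the head at time $t_0$, with size $t_0$, has size comparable to $tc^{1/(2\theta)}$ at a later point. This is $o(c)$ as $c\to0$ exactly when $\theta<\frac12$, that is, $\gamma<3$. The computation is only a motivation, but we shall prove that it gives the correct threshold.

\subsection{Earlier work on multi-dimensional rarefaction waves}
Majda \cite{Majda} posed the problem of constructing rarefaction fronts in several dimensions. Alinhac \cite{Al1,Al2} proved local existence and uniqueness for general systems by a Nash--Moser scheme. His estimates lose derivatives and degenerate at the edges of the fan.

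Luo and Yu \cite{LY1} obtained the first energy estimates without loss of derivatives, and used them in \cite{LY2} to construct the waves. The main theorem of \cite{LY1} concerns two dimensional, isentropic, irrotational flows with $1<\gamma<3$, close to a planar wave issuing from a straight line. It reaches half of the way to the vacuum, uses at least ten derivatives of the solution, and assumes a hierarchy of conditions on a slice $t=\delta$. Its proof rests on acoustical geometry. Jia and Luo \cite{JL1} allowed vorticity in two dimensions, and combined the fans with shocks and vortex sheets. He and He \cite{HH} announce weighted estimates with $s>\frac d2+1$ for small perturbations of planar waves of an ideal gas away from vacuum.

The expansion into vacuum of a gas at rest, including the collapse of a spherical cavity, was studied by Greenspan and Butler \cite{GB}. Analytic flows were treated by Bautin and Deryabin \cite{BD}, and the restriction $1<\gamma<3$ is familiar from that analytic theory. Chen and Chen \cite{CC} proved the uniqueness and $L^2$ stability of planar waves with vacuum. The work closest to ours is that of Jia and Luo \cite{JL2}. They construct fans reaching the vacuum for small two dimensional isentropic perturbations of planar data, when $\gamma\in(1,1.3]\cup\{\frac75,\frac53\}$, and announce a sequel for $\gamma\leqslant\frac53$.

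\subsection{A rough version of the results}
\subsubsection{The setting}
Smooth data are given on one side of a compact hypersurface $\Gamma$. They determine a solution $U^+$ up to a characteristic hypersurface $C_0$ issuing from $\Gamma$. To each point of $\Gamma$ we attach the one dimensional fan in the normal direction. Let $W$ be the deviation of a solution behind $C_0$ from this family of fans, in coordinates which open the fan. We treat two cases:
\begin{itemize}
\item[{\bf G}:] a general system \eqref{system}, and a wave of arbitrary finite strength of the fastest family, assumed simple and genuinely nonlinear;
\item[{\bf V}:] the Euler equations \eqref{Euler}, and the whole wave up to the vacuum.
\end{itemize}

\subsubsection{The statements} Precise versions are given in Section \ref{sec:main}.
\begin{Rough}
Let $d\geqslant2$ and let $s>\frac d2+1$ be an integer.
\begin{enumerate}
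\item In Case G, and in Case V with $1<\gamma<3$, the $H^s$ energy of $W$ at time $t$ is controlled by its $H^s$ energy at time $\delta$, its $H^s$ flux through $C_0$, and a term $O(t^2)$. The constants depend neither on $\delta$ nor on the distance to the vacuum.
\item In the same cases the centered wave exists, is unique, and satisfies $W=O(t)$. This holds for a short time for arbitrary smooth data, and up to any given time for nearly planar data.
\item In Case V, statement (2) is false for every $\gamma\geqslant3$.
\end{enumerate}
\end{Rough}

\subsubsection{Remarks on the results}
\begin{remark}
Statement (1) removes from the main theorem of \cite{LY1} the restrictions on the dimension, vorticity, entropy, shape of $\Gamma$ and width of the fan, as well as the hierarchy of conditions at $t=\delta$. Three derivatives of $W$ suffice for $d=2,3$. Case G covers any equation of state with genuinely nonlinear sound waves, and shows that the absence of derivative loss is not special to gas dynamics. Statements (2) and (3) determine all exponents for which the expansion into vacuum holds for arbitrary smooth data.
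\end{remark}

\begin{remark}[What is not claimed]
In Case G the new point is the estimate; short time existence goes back to \cite{Al1}. Intermediate families are not treated. As in \cite{LY1}, the outer solution is smooth and the flux contains derivatives transversal to $C_0$. Bounding this flux by the Cauchy data costs derivatives. Uniqueness is proved among centered waves, not among all entropy solutions. Finally, in their range of $\gamma$ the authors of \cite{JL2} bound two ordinary derivatives up to the vacuum. We bound one ordinary derivative and all conormal ones.
\end{remark}

\subsection{Comments on the proof}
As in \cite{Al1,JL2}, we open the fan and work with the first order system. It is Fuchsian in the sense of \cite{Ki}: the time derivative appears as $t\partial_t$. We straighten only $C_0$ and the vacuum boundary. Both are known in advance, so no eikonal function enters the estimates.

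\emph{Damping.} All waves of the slower families cross the fan in one direction. They are damped at any desired rate by a weight $e^{-Ku}$, where $u$ is the coordinate across the fan. This weight is a form of the Gronwall argument in $u$ of \cite{LY1}. The remaining component decays like $t^{-1}$ by genuine nonlinearity, and differentiating the equation does not change this rate.

\emph{The vacuum.} We divide the unknowns by the distance to the vacuum and use the logarithm of this distance as coordinate. The vacuum moves to $u=\infty$, the system becomes uniformly hyperbolic, and its coefficients at $t=0$ do not depend on $u$. The fractional powers and logarithms which restrict $\gamma$ in \cite{JL2} are harmless in these variables. The weight $e^{-Ku}$ cannot give uniform bounds here. Instead we need an explicit quadratic form to be positive, and it is positive exactly when $\gamma<3$.

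\emph{Existence and breakdown.} The characteristic problem on $C_0$ is reduced to Cauchy problems by the device of Rendall \cite{Re}. For $\gamma\geqslant3$ we use an integrating factor in the manner of Lax \cite{Lax}.

\subsection{Organization of the paper}
Section \ref{sec:coord} derives the equations and Section \ref{sec:main} states the theorems. Section \ref{sec:energy} proves the energy estimates, Section \ref{sec:exist} constructs the waves, and Section \ref{sec:sharp} treats $\gamma\geqslant3$.

\section{Rarefaction waves in blow-up coordinates}\label{sec:coord}

\subsection{The coordinate system}
Let $\Gamma$ be a smooth compact hypersurface bounding a region $\Omega$ of $\R^d$ or $\R\times\mathbb T^{d-1}$. Its components can be treated separately, so we take it connected. Let $\nu$ be the unit normal pointing into $\Omega$, and let the data $U_0$ be smooth on $\overline\Omega$. Write $A(U,\zeta)=\sum\zeta_iA^i(U)$ and let $\lambda(U,\zeta)$ be its largest eigenvalue. We assume that it is simple at $(U_0(y),\nu(y))$ for $y\in\Gamma$. For \eqref{Euler}, $\lambda=v\cdot\zeta+c|\zeta|$, and we assume $c_0>0$ on $\overline\Omega$.

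Extend $U_0$ smoothly across $\Gamma$ and let $U^+$ be the classical solution near $\Gamma$ on a time interval $[0,T_0]$. For $T_0$ small, the bicharacteristics of $\lambda$ issuing from $\Gamma$ with conormal $\nu$ form a smooth hypersurface $C_0=\{x=\Phi(t,y)\}$, and
\begin{equation}\label{front}
\Phi(0,y)=y,\qquad\partial_t\Phi(0,y)=\nabla_\zeta\lambda(U_0,\nu),\qquad\partial_t\Phi\cdot\zeta=\lambda(U^+,\zeta).
\end{equation}
Here $\zeta$ is any normal to $\Phi(t,\Gamma)$ pointing to the side of $\Omega$. On that side $U^+$ depends only on $U_0$.

Behind $C_0$ we use coordinates of the form
\begin{equation}\label{coord}
x=X(t,y)+tz\,P(t,y),\qquad y\in\Gamma,
\end{equation}
with $z$ bounded, $X(0,y)=y$ and $P(0,y)\cdot\nu\neq0$. After decreasing $T_0$, the map $(\varrho,y)\mapsto X+\varrho P$ is a diffeomorphism on the relevant range of $\varrho=tz$. Let $Y_1,\dots,Y_d$ be the tangential projections to $\Gamma$ of $\partial_1,\dots,\partial_d$. Summing over $j$, we have
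\begin{equation}\label{chain}
\nabla=t^{-1}n\,\partial_z+b^jY_j,\qquad\partial_t|_x=\partial_t-\dot x\cdot\nabla,\qquad\dot x=\partial_tX+z\,\partial_t(tP).
\end{equation}
The vectors $n=\nabla\varrho$ and $b^j=\nabla y^j$ are smooth functions of $(t,tz,y)$, and $n=\nu/(P\cdot\nu)$ at $t=0$.

\subsection{General systems}
In Case G we are given a smooth function $a>0$ on $\Gamma$, the strength of the wave, and an interval $I=[0,\bar u]$ with $\bar u>1$. We assume that
\[
\partial_u\Ub=-a(y)\,\rr(\Ub,\nu(y)),\qquad\Ub(0,y)=U_0(y)
\]
has a solution on $I\times\Gamma$ along which $\lambda(\cdot,\nu)$ is simple and genuinely nonlinear. Here $\rr$ is the eigenvector with $d_U\lambda\cdot\rr=1$. Thus $\lambda(\Ub,\nu)=\lambda(U_0,\nu)-au$.

Take $z=u$, $X=\Phi$ and $P=-a\nu$. Then \eqref{system} becomes
\begin{equation}\label{Usystem}
t\partial_tU+\A\,\partial_uU+t\B^jY_jU+G=0
\end{equation}
with $\A=A(U,n)-\dot x\cdot n$, $\B^j=A(U,b^j)-\dot x\cdot b^j$ and $G=0$. At $t=0$,
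\begin{equation}\label{A0G}
\A=a^{-1}\big(\lambda(\Ub,\nu)-A(U,\nu)\big),
\end{equation}
so $\Ub$ solves \eqref{Usystem} at $t=0$.

\subsection{The ideal gas up to the vacuum}
In Case V we take $I=[0,\infty)$ and
\[
z=e^{-u},\qquad v_*(y)=v_0-\frac{c_0}{\mu}\nu,\qquad X=y+tv_*(y),\qquad P=\frac{\Phi-X}{t}.
\]
Then $C_0=\{u=0\}$, and $z=0$ will be the vacuum boundary. The vector $P$ is smooth, and $P(0,y)=c_0\nu/\theta$ by \eqref{front}. We use the unknown $U=(\qq,\vv,S)$ defined by
\[
q=z\,\qq,\qquad v=v_*(y)+z\,\vv .
\]
Put $\omega=\vv-\partial_t(tP)$, so that $v-\dot x=z\omega$. By \eqref{chain},
\[
\G:=tz\nabla=-n\,\partial_u+tz\,b^jY_j,\qquad tD=t\partial_t+\omega\cdot\G,\qquad t\nabla(zf)=\G f+nf .
\]
Multiply the first two equations of \eqref{Euler} by $t/z$ and the third by $t$. We obtain
\begin{equation}\label{normalized}
\begin{cases}
tD\qq+\mu\qq\,\G\cdot\vv+\qq\,\big(\omega\cdot n+\mu\,n\cdot\vv+\mu t\,b^j\cdot Y_jv_*\big)=0,\\
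tD\vv+\mu\qq e^{2S}\G\qq+(\omega\cdot n)\vv+\mu\qq^2e^{2S}n+t(\omega\cdot b^j)Y_jv_*=0,\\
tDS=0.
\end{cases}
\end{equation}
This has the form \eqref{Usystem}, with coefficients smooth in $(t,z,y,U)$ for $z\in[0,1]$. For any constant $\Lambda>0$ it is symmetrized by
\[
H=\mathrm{diag}\big(e^{2S},\,\mathrm{Id},\,\Lambda c_0^2/\mu^2\big).
\]
Let $\Ub=(q_0,c_0\nu/\mu,S_0)(y)$. At $t=0$ and $U=\Ub$ we have $n=\theta\nu/c_0$ and $\omega=-c_0\nu$. It follows that $\Ub$ solves \eqref{normalized} at $t=0$.

\subsection{The equation for the perturbation}
In both cases $W=U-\Ub$ satisfies
\begin{equation}\label{Wsystem}
t\partial_tW+\A\,\partial_uW+t\B^jY_jW+\M W=tF.
\end{equation}
Here $-tF(t,u,y)$ is the left side of \eqref{Usystem} at $U=\Ub$, and $\M$ is defined by Taylor's formula from
\[
\M W=\big[\A(U)-\A(\Ub)\big]\partial_u\Ub+t\big[\B^j(U)-\B^j(\Ub)\big]Y_j\Ub+G(U)-G(\Ub).
\]
For some $R_0>0$, the functions $H,H^{-1},\A,\B^j,\M,F$ are smooth, with all derivatives bounded, on $[0,T_0]\times I\times\Gamma\times\{|W|\leqslant R_0\}$. The matrices $H\A$ and $H\B^j$ are symmetric. We write $H_0,\A_0,\M_0$ for the values at $t=0$, $W=0$. Define
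\begin{equation}\label{kappa}
\kappa_\gamma=\theta-\tfrac12+\sqrt{\tfrac12+2\theta^2}.
\end{equation}
Then $\kappa_\gamma>\theta$. The inequality $\kappa_\gamma<1$ is equivalent to $(\theta-\frac12)(\theta+\frac72)<0$, that is, to $\gamma<3$.

\begin{lemma}\label{structure}
\begin{enumerate}
\item[(a)] $H_0\A_0\geqslant0$, its kernel is a line $\R\rr$, and $\la\rr,H_0\M_0\rr\ra=\la\rr,H_0\rr\ra$.
\item[(b)] If $U=U^+$ on $C_0$, then on $C_0$ the matrix $H\A$ is nonnegative with one dimensional kernel.
\item[(c)] In Case V, $H_0,\A_0,\M_0$ do not depend on $u$. If $\kappa>\kappa_\gamma$ and $\Lambda$ is large, then $\la W,H_0(\M_0+\kappa)W\ra$ is positive definite.
\end{enumerate}
\end{lemma}

\begin{proof}
In Case G, the first two claims of (a) follow from \eqref{A0G}. Moreover $\M_0W=(d_UA(\Ub,\nu)\cdot W)\rr$. Differentiating $A\rr=\lambda\rr$ along $\rr$ and pairing with $H_0\rr$ gives
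\[
\la\rr,H_0\M_0\rr\ra=(d_U\lambda\cdot\rr)\la\rr,H_0\rr\ra=\la\rr,H_0\rr\ra.
\]
On $C_0$, \eqref{front} gives $\A=\lambda(U^+,-n)-A(U^+,-n)$, which proves (b).

In Case V, \eqref{front} gives $-\omega\cdot n=c|n|$ on $C_0$. So the eigenvalues of $\A$ there are $0$, $c|n|$ and $2c|n|$, the first being simple. This is (b). Now write
\[
W=\Big(q_0\xi_1,\ \frac{c_0}\mu(\xi_2\nu+\xi'),\ \xi_3\Big),\qquad\xi'\perp\nu.
\]
Using $\theta/\mu=1-\theta$, the linearization of \eqref{normalized} at $t=0$ is
\begin{align*}
&(t\partial_t+\theta\partial_u)\xi_1-\theta\partial_u\xi_2+\xi_2=0,\\
&(t\partial_t+\theta\partial_u)\xi_2-\theta\partial_u\xi_1+2\theta\xi_1+(1-2\theta)\xi_2+2\theta\xi_3=0,\\
&(t\partial_t+\theta\partial_u)\xi'-\theta\xi'=0,\qquad(t\partial_t+\theta\partial_u)\xi_3=0.
\end{align*}
Hence, up to the common factor $c_0^2/\mu^2$,
\begin{align*}
\la W,H_0W\ra&=\xi_1^2+\xi_2^2+|\xi'|^2+\Lambda\xi_3^2,\\
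\la W,H_0\A_0W\ra&=\theta\big((\xi_1-\xi_2)^2+|\xi'|^2+\Lambda\xi_3^2\big),\\
\la W,H_0\M_0W\ra&=(1+2\theta)\xi_1\xi_2+(1-2\theta)\xi_2^2+2\theta\xi_2\xi_3-\theta|\xi'|^2.
\end{align*}
The kernel of $\A_0$ is $\{\xi_1=\xi_2,\ \xi'=0,\ \xi_3=0\}$. On it the first and third forms both equal $2\xi_1^2$, which gives (a). For $\kappa>0$, the $(\xi_1,\xi_2)$ block of the form in (c) is positive definite if and only if $4\kappa(\kappa+1-2\theta)>(1+2\theta)^2$, that is, $\kappa>\kappa_\gamma$. The coefficient of $|\xi'|^2$ is $\kappa-\theta>0$. The term $2\theta\xi_2\xi_3$ is absorbed when $\Lambda$ is large.
\end{proof}

\section{Energy norms and the main theorem}\label{sec:main}

\subsection{Domains, energies and fluxes}
For $0<\delta<T\leqslant T_0$ consider
\[
\mathcal D=\{\delta\leqslant t\leqslant T,\ 0\leqslant u\leqslant u^*(t,y)\},
\]
where $u^*$ is $C^1$, takes values in $I\cap[\frac12,\infty)$, and $|\nabla_yu^*|\leqslant1$. We call $\mathcal D$ \emph{admissible} for a solution $W$ if
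\begin{equation}\label{outflow}
H\big(\A-t\partial_tu^*-t(Y_ju^*)\B^j\big)\geqslant0\qquad\text{on }u=u^*.
\end{equation}
This holds if the lateral boundary is spacelike, or is a rarefaction front as in \cite{LY1}. Let $\Sigma_t$ be the time slices of $\mathcal D$.

We write $Z^\alpha=\partial_u^kY_{j_1}\cdots Y_{j_l}$ and $|\alpha|=k+l$. Define
\begin{align*}
\|W(t)\|_s^2&=\sup_{u_1}\sum_{|\alpha|\leqslant s}\int_{\Sigma_t\cap\{|u-u_1|\leqslant1\}}|Z^\alpha W|^2\,du\,dy,\\
\mathscr F_s(t)&=\sum_{|\alpha|\leqslant s}\int_\Gamma\la Z^\alpha W,H\A\,Z^\alpha W\ra\big|_{u=0}\,dy .
\end{align*}
In Case G, $\|\cdot\|_s$ is equivalent to the usual $H^s$ norm. In Case V it is the uniformly local norm of \cite{Kato}. The norm $\|W\|_{C^1}$ is taken on $\Sigma_t$ in the variables $(u,y)$. By Lemma \ref{structure}(b), $\mathscr F_s\geqslant0$ when $U=U^+$ on $C_0$.

\subsection{The parameter $\varepsilon$}
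Fix an integer $s>\frac d2+1$, and an integer $m$ which is large depending on $s$. Let $W^{(0)}=U^+|_{C_0}-\Ub|_{u=0}$. Let $\varepsilon>0$ bound the $C^m$ norms of the three smooth functions
\begin{equation}\label{eps}
F,\qquad t^{-1}W^{(0)},\qquad t^{-1}\big(\A|_{W=0}-\A_0\big).
\end{equation}
Constants below may depend on $s$, $T_0$, the exponent $\kappa$, and an upper bound for $\varepsilon$. They may also depend on finitely many bounds for $\Gamma$ and the coefficients, including the lower bounds implicit in Lemma \ref{structure}. They never depend on $\delta$ or $u^*$.

We shall need $\varepsilon T$ to be small. For arbitrary smooth data this is achieved by taking $T$ small. For planar data ($\Gamma$ flat, $U_0$ and $a$ constant) the functions \eqref{eps} vanish. Suppose the data and $\Gamma$ are $\varepsilon'$-close to planar ones in a sufficiently high Sobolev norm. Then, for $\varepsilon'$ small, Section \ref{sec:coord} applies with any prescribed $T_0$, with uniform constants and $\varepsilon\leqslant C\varepsilon'$. So we may take $T=T_0$. This is the regime of \cite{LY1,JL1,JL2}.

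\subsection{The theorems}
\begin{MainTheorem}[A priori estimates]
Let $-1<\kappa<1$ in Case G. Let $1<\gamma<3$ and $\kappa_\gamma<\kappa<1$ in Case V, with $\Lambda$ as in Lemma \ref{structure}. There are constants $\varepsilon_0,C>0$ with the following property. Let $W$ be a smooth solution of \eqref{Wsystem} on an admissible domain, with $|W|\leqslant R_0$ and $U=U^+$ on $C_0$. Put
\[
\mathscr I(t)=\Big(\frac t\delta\Big)^{\kappa}\|W(\delta)\|_s+\Big(\int_\delta^t\Big(\frac t\tau\Big)^{2\kappa}\mathscr F_s(\tau)\frac{d\tau}\tau\Big)^{1/2}+\varepsilon t .
\]
If $\sup_{[\delta,T]}\mathscr I+\int_\delta^T\mathscr I\,\frac{dt}t\leqslant\varepsilon_0$, then
\begin{equation}\label{main}
\|W(t)\|_s\leqslant C\mathscr I(t)\qquad\text{for }\delta\leqslant t\leqslant T.
\end{equation}
In particular, if $\|W(\delta)\|_s\leqslant\varepsilon\delta$, $\int_\delta^t\mathscr F_s\frac{d\tau}\tau\leqslant\varepsilon^2t^2$ for all $t$, and $\varepsilon T$ is small, then $\|W(t)\|_s^2\leqslant C\varepsilon^2t^2$.
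\end{MainTheorem}

\begin{remark}
In Case G we may take $\kappa<0$. Then $\|W(\delta)\|_s$ only has to be small, and need not vanish with $\delta$. Its influence decays like $(\delta/t)^{|\kappa|}$.
\end{remark}

\begin{theorem}[Existence and uniqueness]\label{thm:exist}
Consider Case G, or Case V with $1<\gamma<3$. There are $\varepsilon_0,C>0$ such that the following holds if $T\leqslant T_0$ and $\varepsilon T\leqslant\varepsilon_0$. Equation \eqref{Wsystem} has a smooth solution for $0<t\leqslant T$, with $U=U^+$ on $C_0$. It is defined for $0\leqslant u\leqslant\bar u-C\varepsilon t$ in Case G, and for all $u\geqslant0$ in Case V. Moreover:
\begin{enumerate}
\item[(i)] $\|W(t)\|_s\leqslant C\varepsilon t$, and $\|W(t)\|_{s'}\leqslant C_{s'}t$ for every $s'$.
\item[(ii)] It is the only $C^1$ solution on this domain with the same trace on $C_0$ for which $|W|\leqslant R_0$ and $\|W(t)\|_{C^1}$ is bounded and tends to $0$ as $t\to0$.
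\item[(iii)] For $u_0\in[0,1]$ in Case G, and $u_0\geqslant0$ in Case V, there is a characteristic hypersurface $u=f(t,y;u_0)$ issuing from $\Gamma$. It satisfies $f=u_0+O(\varepsilon t)$ and $\partial_{u_0}f=1+O(\varepsilon t)$, so these fronts form a foliation.
\end{enumerate}
\end{theorem}

\begin{corollary}[Expansion into vacuum]\label{cor:vacuum}
Let $1<\gamma<3$. Let $(\rho_0,v_0,S_0)$ be smooth on $\overline\Omega$ and constant outside a compact set, with $\inf\rho_0>0$, and let $\rho_0=0$ outside $\overline\Omega$. For some $T>0$ the Euler equations have a bounded weak solution with these data, which conserves energy and entropy and whose conserved densities are continuous for $t>0$. It consists of $U^+$, a centered rarefaction wave, and vacuum. The vacuum boundary is $x=y+tv_*(y)$. In the fan, uniformly up to this boundary,
\begin{equation}\label{grad}
c=zc_0\big(1+O(t)\big),\qquad\nabla c=\frac{\gamma-1}{\gamma+1}\frac\nu t+O(1),\qquad\nabla v=\frac2{\gamma+1}\frac{\nu\otimes\nu}t+O(1).
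\end{equation}
\end{corollary}

If gas is given on both sides of $\Gamma$ and the two vacuum velocities satisfy $v_*^-\cdot\nu<v_*^+\cdot\nu$, the two solutions have disjoint supports for small $t>0$. Together they solve the rarefaction--vacuum--rarefaction Riemann problem, with no compatibility conditions.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $\gamma\geqslant3$ and $d\geqslant2$. Take $(c_0,v_0,S_0)=(1,0,0)$ for $r=|x|>1$ and vacuum for $r<1$. For no $T>0$ is there a radial isentropic solution on $(0,T]$ with the following properties.
\begin{enumerate}
\item[(i)] The gas occupies $r>r_*(t)$, where $r_*$ is Lipschitz, $r_*(0)=1$ and $r_*(t)<1+t$. It is in its initial state for $r\geqslant1+t$.
\item[(ii)] $(c,v)$ is bounded and continuous on $r\geqslant r_*(t)$, and $C^2$ on $r_*(t)<r\leqslant1+t$. We have $c>0$ in the gas and $c=0$ on $r=r_*(t)$.
\item[(iii)] For every $t_1>0$, $\nabla c$ and $\nabla v$ are bounded for $t\geqslant t_1$.
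\end{enumerate}
In particular, Theorem \ref{thm:exist} is false in Case V for every $\gamma\geqslant3$.
\end{theorem}

\section{The energy estimates}\label{sec:energy}

\subsection{The positivity lemma}
For $K\geqslant0$ and an integer $k\geqslant0$, set
\[
Q_k=H_0\big(\M_0+k\,\partial_u\A_0\big)-\tfrac12\partial_u(H_0\A_0)+\tfrac K2H_0\A_0 .
\]

\begin{lemma}\label{positivity}
Let $\kappa>-1$. In Case G, and in Case V for any $\gamma>1$, there are $K\geqslant0$ and $\sigma>0$ such that
\[
\la\xi,Q_k\xi\ra\geqslant(\sigma-\kappa)\la\xi,H_0\xi\ra\qquad\text{for all }\xi\text{ and }0\leqslant k\leqslant s.
\]
In Case V with $\kappa>\kappa_\gamma$ and $\Lambda$ large, we can take $K=0$.
\end{lemma}

\begin{proof}
Differentiate $\A_0\rr=0$ and $H_0\A_0\rr=0$ in $u$. Since $H_0\A_0$ is symmetric, we get
\begin{equation}\label{null}
\la\rr,H_0(\partial_u\A_0)\rr\ra=\la\rr,\partial_u(H_0\A_0)\rr\ra=0.
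\end{equation}
By Lemma \ref{structure}(a), $\la\rr,(Q_k+\kappa H_0)\rr\ra=(1+\kappa)\la\rr,H_0\rr\ra>0$. The set of $(u,y,\xi)$ with $|\xi|=1$ is compact in Case G, and in Case V nothing depends on $u$. Thus $Q_k+\kappa H_0$ is uniformly positive near the zero set of $\la\xi,H_0\A_0\xi\ra$, for all $K\geqslant0$. Away from this set it is positive once $K$ is large. The last claim is Lemma \ref{structure}(c).
\end{proof}

\subsection{The fundamental energy inequality}
The next statement requires no smallness depending on $s$. It uses only the form of \eqref{Wsystem}, the bounds on its coefficients, and the matrices $H_0,\A_0,\M_0$. In particular, $H$ may depend on $t$.

\begin{proposition}\label{prop:energy}
Let $\kappa$ be as in the Main Theorem and let $s>\frac d2+1$ be any integer. Let $W$ be a smooth solution on an admissible domain, with $H\A\geqslant0$ on $u=0$. Suppose that
\begin{equation}\label{bootstrap}
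|W|\leqslant R_0,\qquad\|W(t)\|_{C^1}\leqslant1,\qquad\int_\delta^T\|W(t)\|_{C^1}\frac{dt}t\leqslant1 .
\end{equation}
Then \eqref{main} holds, with $\varepsilon$ replaced by $\sup_t\|F(t)\|_s$ in the definition of $\mathscr I$.
\end{proposition}

\begin{proof}
Write $W_\alpha=Z^\alpha W$ and $\mathfrak e(t)=t+\|W(t)\|_{C^1}$. For $Z^\alpha=\partial_u^kY_{j_1}\cdots Y_{j_l}$ we define the weighted order $[\alpha]=k+2l$.

\smallskip\noindent\emph{Step 1: commutation.} The slice $\Sigma_t$ is a union of pieces $\{u_1\leqslant u\leqslant u_1+1\}$ and one piece $\{u_1\leqslant u\leqslant u^*\}$ whose thickness is bounded above and below. These are uniformly Lipschitz domains. On each of them we have $H^s\subset C^1$ and the Moser inequalities \cite[Ch.~13]{Taylor}: for $|\alpha|\leqslant s$,
\begin{align*}
\|Z^\alpha(fg)\|_{L^2}&\leqslant C\big(\|f\|_{L^\infty}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{L^\infty}\big),\\
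\|[Z^\alpha,f]g\|_{L^2}&\leqslant C\big(\|f\|_{C^1}\|g\|_{H^{s-1}}+\|f\|_{H^s}\|g\|_{L^\infty}\big).
\end{align*}
By the Moser estimate for compositions, $\A-\A_0$, $\M-\M_0$ and $H-H_0$ are $O(\mathfrak e)$ in $C^1$ and $O(t+\|W\|_s)$ in $H^s$. Applying $Z^\alpha$ to \eqref{Wsystem} therefore gives
\begin{equation}\label{commuted}
\big(t\partial_t+\A\partial_u+t\B^jY_j\big)W_\alpha+(\M_0+k\,\partial_u\A_0)W_\alpha=L_\alpha+\mathcal R_\alpha,
\end{equation}
where
\[
\|\mathcal R_\alpha\|_0\leqslant C\mathfrak e\|W\|_s+Ct\|F\|_s.
\]
Here $\mathcal R_\alpha$ collects the source, the terms with $\A-\A_0$ or $\M-\M_0$, and the commutator with $t\B^jY_j$. The term $L_\alpha$ is the remaining part of the commutator with $\A_0\partial_u+\M_0$. In it, either a $Y_j$ or at least two $\partial_u$'s fall on $\A_0$, or a derivative falls on $\M_0$. Hence
\begin{equation}\label{triangular}
|L_\alpha|\leqslant C\sum|W_{\alpha'}|,\qquad\text{summed over }|\alpha'|\leqslant|\alpha|,\quad[\alpha']<[\alpha],\quad l'\leqslant l.
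\end{equation}

\smallskip\noindent\emph{Step 2: the energy identity.} Take $K$ and $\sigma$ from Lemma \ref{positivity}, with $K=0$ in Case V. For $u_1\in I$ and a small $\eta>0$, put
\[
\phi=e^{-Ku-\eta\sqrt{1+(u-u_1)^2}},\qquad E_{u_1}(t)=\sum_{|\alpha|\leqslant s}\eta^{2[\alpha]}\int_{\Sigma_t}\phi\,\la W_\alpha,HW_\alpha\ra .
\]
Since either $I$ is bounded or $K=0$, $\sup_{u_1}E_{u_1}$ is comparable to $\|W\|_s^2$. The equation gives $|t\partial_tW|\leqslant C\mathfrak e$, so the total derivative $t\partial_tH$ is $O(\mathfrak e)$. Likewise $\partial_u(H\A)=\partial_u(H_0\A_0)+O(\mathfrak e)$. Pairing \eqref{commuted} with $2\phi HW_\alpha$ yields
\begin{multline*}
t\partial_t\big(\phi\la W_\alpha,HW_\alpha\ra\big)+\partial_u\big(\phi\la W_\alpha,H\A W_\alpha\ra\big)+t\,\mathrm{div}_\Gamma\big(\phi\la W_\alpha,H\B^jW_\alpha\ra Y_j\big)\\
=-2\phi\la W_\alpha,Q_kW_\alpha\ra+O(\eta+\mathfrak e)\,\phi|W_\alpha|^2+2\phi\la W_\alpha,H(L_\alpha+\mathcal R_\alpha)\ra .
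\end{multline*}
Multiply by $\eta^{2[\alpha]}$, sum, and integrate over $\Sigma_t$. The lateral boundary term has a favorable sign by \eqref{outflow}. The term at $u=0$ is at most $C\mathscr F_s$. By \eqref{triangular}, the $L_\alpha$ contribute at most $C\eta E_{u_1}$, with $C$ independent of $\eta$. We fix $\eta$ so small that all the $O(\eta)$ terms are absorbed by $\sigma$. As $\phi$ is summable over the pieces of $\Sigma_t$, we obtain
\begin{equation}\label{diffineq}
t\frac d{dt}E_{u_1}\leqslant2\kappa E_{u_1}+C\mathscr F_s+C\mathfrak e\|W\|_s^2+Ct\|F\|_s\|W\|_s .
\end{equation}

\smallskip\noindent\emph{Step 3: Gronwall's inequality.} Let $N(t)=\sup_{\delta\leqslant\tau\leqslant t}\tau^{-\kappa}\|W(\tau)\|_s$. Multiply \eqref{diffineq} by $t^{-2\kappa-1}$, integrate, and take the supremum over $u_1$. This gives
\[
N(t)^2\leqslant C\Big(N(\delta)^2+\int_\delta^t\tau^{-2\kappa}\mathscr F_s\frac{d\tau}\tau+N(t)\int_\delta^t\tau^{-\kappa}\|F\|_s\,d\tau+\int_\delta^t\mathfrak eN^2\frac{d\tau}\tau\Big).
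\]
Since $\kappa<1$, we have $\int_\delta^t\tau^{-\kappa}d\tau\leqslant Ct^{1-\kappa}$. By \eqref{bootstrap}, $\int_\delta^T\mathfrak e\frac{d\tau}\tau\leqslant T_0+1$. Young's and Gronwall's inequalities finish the proof.
\end{proof}

\subsection{Closing the bootstrap argument}
\begin{proof}[Proof of the Main Theorem]
For $\varepsilon_0$ small, the last two bounds of \eqref{bootstrap} hold strictly near $t=\delta$. As long as they hold, Proposition \ref{prop:energy} gives \eqref{main}, hence $\|W\|_{C^1}\leqslant C\mathscr I$. For $C\varepsilon_0\leqslant\frac12$ this improves both bounds, so they hold up to $T$. For the last assertion, split the flux integral into dyadic intervals. Since $\kappa<1$, we get $\mathscr I\leqslant C\varepsilon t$.
\end{proof}

\begin{remark}
The energies of \cite{LY1} allow the purely tangential derivatives of top order to be larger by a factor $t^{-1}$. Such mixed bounds also follow in Case G. Suppose that $s-1>\frac d2+1$, that $\varepsilon$ is small, and that the flux is as in the last assertion of the Main Theorem. Suppose that $\|W_\alpha(\delta)\|_0\leqslant\varepsilon\delta$ for $|\alpha|\leqslant s$, except that the bound is $\varepsilon$ when $l=s$. The theorem with $\kappa=-\frac12$, at orders $s$ and $s-1$, gives $\|W\|_s\leqslant C\varepsilon$ and $\|W\|_{C^1}\leqslant C\varepsilon t$. So $\|\mathcal R_\alpha\|_0\leqslant C\varepsilon t$. By \eqref{triangular}, Steps 2 and 3 apply to the indices with $l<s$ alone, and give $\|W_\alpha(t)\|_0\leqslant C\varepsilon t$ for all of them.
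\end{remark}

\section{Construction of the rarefaction waves}\label{sec:exist}

We prove Theorem \ref{thm:exist}. Increasing $s$ and $m$ if necessary, we assume $s>\frac d2+4$. Let $\mathcal N(W)$ be the left side of \eqref{Wsystem} minus $tF$.

\subsection{The transversal derivatives on $C_0$}
\begin{lemma}\label{jets}
If $\varepsilon T$ is small, there is a smooth $W^\sharp$ on $[0,T]\times I\times\Gamma$, supported in $u\leqslant\frac14$, with $W^\sharp=W^{(0)}$ on $u=0$ and $\|t^{-1}W^\sharp\|_{C^{s+2}}\leqslant C\varepsilon$. The function $F^\sharp=-t^{-1}\mathcal N(W^\sharp)$ is smooth with bounded derivatives, vanishes to infinite order at $u=0$, and satisfies $\|F^\sharp\|_s\leqslant C\varepsilon$.
\end{lemma}

\begin{proof}
We determine $W^{(k)}=\partial_u^kW^\sharp|_{u=0}$ as smooth functions on $[0,T]\times\Gamma$ vanishing at $t=0$. Let $H^+$ and $\A^+$ be the coefficients at $u=0$, $W=W^{(0)}$. By Lemma \ref{structure}(b), $\A^+$ is self-adjoint for $H^+$, its kernel is spanned by a smooth $H^+$-unit vector $\rr(t,y)$, and it is invertible on $\rr^\perp$. We have
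\[
\partial_u^k\mathcal N|_{u=0}=\A^+W^{(k+1)}+N_k,
\]
where $N_k$ involves only $W^{(0)},\dots,W^{(k)}$. This vanishes if and only if
\begin{equation}\label{solvable}
\la\rr,H^+N_k\ra=0
\end{equation}
and the $\rr^\perp$ component of $W^{(k+1)}$ is $-(\A^+)^{-1}N_k$. For $k=0$, \eqref{solvable} holds because $U^+$ is a smooth solution near $C_0$ for $t>0$.

Let $k\geqslant1$. Suppose that $W^{(0)},\dots,W^{(k-1)}$ and the $\rr^\perp$ component of $W^{(k)}$ have been found, and vanish at $t=0$. Then
\[
N_k=\big(t\partial_t+t\B^jY_j+\M_0+k\,\partial_u\A_0+tJ_k\big)W^{(k)}+\mathbf 1_{k=1}\big(d_W\A\cdot W^{(1)}\big)W^{(1)}+tg_k,
\]
with known smooth $J_k$ and $g_k$. Write the $\rr$ component of $W^{(k)}$ as $tf\rr$. By Lemma \ref{structure}(a) and \eqref{null}, $\la\rr,H^+(\M_0+k\partial_u\A_0)\rr\ra=1$ at $t=0$. So \eqref{solvable} becomes
\[
t(\partial_t+\beta^jY_j)f+2f=g+t(hf+h'f^2),\qquad\beta^j=\la\rr,H^+\B^j\rr\ra,
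\]
with smooth $g,h,h'$, and $h'=0$ for $k\geqslant2$. Along the flow of $\partial_t+\beta^jY_j$ this is an ordinary differential equation with a regular singular point. Its bounded solution is given by
\[
f(t)=\int_0^1\varsigma\,\big[g+\varsigma t\,(hf+h'f^2)\big](\varsigma t)\,d\varsigma .
\]
By contraction, $f$ exists for small $t$ and is smooth up to $t=0$. It satisfies
\[
|f(t)|\leqslant\sup|g|+C\int_0^t\big(|f|+|h'||f|^2\big)\,d\tau.
\]
For $k\geqslant2$ the equation is linear, so $f$ exists on $[0,T]$. For $k=1$ we have $|g|\leqslant C\varepsilon$, so the same is true when $\varepsilon T$ is small. Now $N_k$ vanishes at $t=0$, and the induction continues.

Each step uses finitely many derivatives of the previous ones, and every term of $g$ contains $F$ or a previously determined component. Hence, for $m$ large, $\|t^{-1}W^{(k)}\|_{C^{s+2}}\leqslant C\varepsilon$ for $k\leqslant s+2$. Finally we take the Borel sum
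\[
W^\sharp=\sum_k\chi(u/\delta_k)\frac{u^k}{k!}W^{(k)},
\]
where $\chi=1$ near $0$ and $\chi$ is supported in $[-1,1]$. We choose $\delta_k=\frac14$ for $k\leqslant s+2$. We choose the other $\delta_k$ so small that the $k$-th term, divided by $t$, has $C^{k-1}$ norm at most $2^{-k}\varepsilon$.
\end{proof}

\subsection{Approximate solutions and the limit}
The remainder $V=W-W^\sharp$ must solve a system of the form \eqref{Wsystem} with source $tF^\sharp$. Since $W^\sharp=O(t)$, this system has the same $H_0,\A_0,\M_0$. Fix $\kappa$ as in the Main Theorem. We solve for $V$ with $V(\delta)=0$ on the domain defined by
\[
u^*=\bar u-C_1\varepsilon t\quad\text{(Case G)},\qquad u^*=R+C_1\log(T/t)\quad\text{(Case V)},
\]
where $R\geqslant1$ is arbitrary.

\emph{The a priori bound.} Let $V$ be a smooth solution on $[\delta,t_1]$ which vanishes to infinite order at $u=0$. Its flux is zero. If the domain is admissible and \eqref{bootstrap} holds, Proposition \ref{prop:energy} gives
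\begin{equation}\label{Vbound}
\|V(t)\|_s\leqslant C_2\varepsilon t,
\end{equation}
with $C_2$ independent of $C_1$, $\delta$ and $R$. Conversely, assume \eqref{Vbound} with $2C_2$. Then \eqref{bootstrap} holds for $\varepsilon T$ small, and $H\A\geqslant H_0\A_0-C\varepsilon t\geqslant-C\varepsilon t$. Hence \eqref{outflow} holds for a suitable $C_1$. In Case G, $u^*>1$ for $\varepsilon T$ small. By continuity, \eqref{Vbound} holds on $[\delta,t_1]$.

\emph{Continuation.} We use the classical local existence theorem \cite{Kato}, \cite[Ch.~16]{Taylor}. Consider a symmetrizable system on $\R\times\Gamma$ whose coefficients have bounded derivatives, with smooth compactly supported data and source. It has a smooth solution for a time which depends only on the system and on the $H^s$ norm of the data.

Extend the coefficients to all $u\in\R$ and all $V$, preserving symmetry and the positivity of $H$. Extend $F^\sharp$ and $V(t_1)$ by zero to $u<0$. Cut off $F^\sharp$ beyond the domain, and extend $V(t_1)$ past $u^*(t_1)$ with compact support and comparable $H^s$ norm. We obtain a smooth solution on $[t_1,t_1+\tau]$, where $\tau>0$ may depend on $\delta$ and $R$ but not on $t_1$.

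This solution vanishes for $u\leqslant0$. Indeed, there it satisfies
\[
t\partial_tV+\A|_{V=0}\,\partial_uV+t\B^j|_{V=0}\,Y_jV=O(|V|),
\]
because $V$ is bounded in $C^1$. At $u=0$ the matrix $H\A|_{V=0}$ equals $H^+\A^+\geqslant0$. So the $L^2$ energy on $\{u\leqslant0\}$ has a boundary term of favorable sign, and it stays zero by Gronwall's inequality. Thus $V$ still vanishes to infinite order at $u=0$, and \eqref{Vbound} persists. After finitely many steps we reach $T$.

\emph{The limit.} Proposition \ref{prop:energy} at order $s'$ now gives $\|V(t)\|_{s'}\leqslant C_{s'}t$ for every $s'$, uniformly in $\delta$ and $R$. Time derivatives are bounded for $t>0$ by the equation. Let $\delta\to0$ and $R\to\infty$. By the Arzel\`a--Ascoli theorem a subsequence converges smoothly on compact sets. The limit $W=W^\sharp+V$ is a solution satisfying (i).

\subsection{Uniqueness}\label{sec:unique}
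Let $W$ be this solution, let $W'$ be another one as in (ii), and put $\Delta=W'-W$. With the coefficients evaluated at $W$,
\[
\big(t\partial_t+\A\partial_u+t\B^jY_j+\M_0\big)\Delta=O\big(t+\|W\|_{C^1}+\|W'\|_{C^1}\big)|\Delta|,\qquad\Delta|_{u=0}=0.
\]
Take $K>0$ from Lemma \ref{positivity} with $\kappa=-\frac12$, and let $E=\int e^{-Ku}\la\Delta,H\Delta\ra$. This is finite and bounded, also in Case V. The lateral boundary term has a favorable sign in Case G and is absent in Case V. The identity of Step 2 gives $tE'\leqslant(-1+o(1))E$ as $t\to0$. So $t^{1/2}E$ is nonincreasing near $t=0$ and tends to $0$ there, which forces $E=0$ for small $t$. For later times $tE'\leqslant CE$. This proves (ii).

In Case V this argument applies to any two solutions as in (ii), for every $\gamma>1$.

\subsection{The fronts and the vacuum boundary}
The hypersurface $u=f(t,y)$ is characteristic for $\lambda$ when $t\partial_tf$ is the smallest eigenvalue of $\A-t(Y_jf)\B^j$. For $\varepsilon T$ and $\nabla_yf$ small, this eigenvalue is simple and has the form $t\mathcal H(t,f,y,\nabla_yf)$. By (i) and Lemma \ref{structure}(a), $\mathcal H$ is bounded in $C^3$ in its last three arguments, and $\mathcal H(t,\cdot,\cdot,0)=O(\varepsilon)$ in $C^3$. The method of characteristics for $\partial_tf=\mathcal H$, $f|_{t=0}=u_0$, then gives a solution on $[0,T]$. The quantities $f-u_0$, $\nabla_yf$ and $\partial_{u_0}f-1$ are $O(\varepsilon t)$, and $f=0$ for $u_0=0$. This proves (iii) and completes the proof of Theorem \ref{thm:exist}.

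\begin{proof}[Proof of Corollary \ref{cor:vacuum}]
We have $c=z\mu\qq e^S$, $v=v_*+z\vv$ and $\|W\|_{C^1}=O(t)$. The identity $t\nabla(zf)=\G f+nf$, with $n=\theta\nu/c_0+O(t)$, gives \eqref{grad}. The solution is smooth in the fan and continuous across $C_0$. Since $v$ and $S$ are bounded, the densities and fluxes of mass, momentum, energy and entropy tend to zero uniformly as $z\to0$. Integrating by parts on $\{z>z_0\}$ and letting $z_0\to0$ shows that their extensions by zero satisfy the conservation laws. The fan has width $O(t)$, so the data are attained in $L^1_{\rm loc}$.
\end{proof}

\section{Breakdown for $\gamma\geqslant3$}\label{sec:sharp}

We prove Theorem \ref{thm:sharp}. Now $\mu\geqslant1$, and $v$ denotes the radial velocity. Suppose that a solution with properties (i)--(iii) exists. We restrict to times so small that $r_*\geqslant\frac12$. We shall follow incoming characteristics which enter the fan at a time $t_0\to0$. All constants are independent of $t_0$.

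\subsection{The equations along an incoming characteristic}
Put
\[
D_-=\partial_t+(v-c)\partial_r,\quad h=-\frac{(d-1)v}r,\quad\ell=v-\frac c\mu,\quad w=\partial_r\ell,\quad w_+=\partial_r\Big(v+\frac c\mu\Big).
\]
The Euler equations give
\begin{equation}\label{radial}
D_-\ell=-hc,\qquad D_-\log c=\mu(h-w_+).
\end{equation}
Let $r_-(t)$ be the integral curve of $D_-$ starting from $(t_0,1+t_0)$. By (iii), $D_-\log c$ is bounded along it, so it never reaches the vacuum. It cannot return to $r=1+t$. On that line $\ell=-1/\mu$ is constant and $D_-\ell=0$, so $w=0$ at $t=t_0$. Along the curve, $-\mu\ell=1+O(t)$ and $r=1+O(t)$.

Differentiate the first equation of \eqref{radial} in $r$, and use $\partial_rv=\frac12(w_++w)$ and $\partial_rc=\frac\mu2(w_+-w)$. We get
\[
D_-w=-\frac{1+\mu}2w^2+\frac{\mu-1}2w_+w+\frac{(d-1)(\mu\ell+2c)}{2r}w_++O(1+|w|).
\]
Define
\[
j=\frac{\mu-1}{2\mu}\in\big[0,\tfrac12\big),\qquad k(c,\ell,r)=-\frac{(d-1)(\mu\ell+2c)}{2\mu r}.
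\]
Eliminating $w_+$ by the second equation of \eqref{radial} gives
\[
D_-w=-\frac{1+\mu}2w^2+(k-jw)\,D_-\log c+O(1+|w|).
\]
To remove the term with $D_-\log c$, set $J(c)=\int_c^1\varsigma^{j-1}d\varsigma$ and
\[
\Psi=\int_c^1k(\varsigma,\ell,r)\,\varsigma^{j-1}d\varsigma=\frac{d-1}{2\mu r}\Big(-\mu\ell\,J(c)-\frac{2(1-c^{j+1})}{j+1}\Big),\qquad\Theta=c^jw+\Psi .
\]
Since $c$, $D_-\ell$ and $D_-r$ are bounded and $\mu\geqslant1$, we obtain
\begin{equation}\label{Theta}
D_-\Theta\leqslant-\tfrac12c^jw^2+C\big(1+|J(c)|\big),\qquad\Theta(t_0)=0.
\end{equation}

\subsection{The gradient is large where $c$ is small}
As $c\to0$, $J\to\infty$ if $j=0$, while $J\to\frac1j>\frac2{j+1}$ if $j>0$. Hence there are $g_0>0$ and $c_1\in(0,1)$ such that, for small $t$,
\[
\Psi\geqslant g_0J(c)\qquad\text{whenever }c\leqslant c_1.
\]
We claim that $D_-\Theta\leqslant C$ as long as $\Theta\leqslant1$. If $j>0$ or $c\geqslant c_1$, then $J$ is bounded and this follows from \eqref{Theta}. If $j=0$ and $c\leqslant c_1$, then $w\leqslant1-g_0J$, so $-\frac12w^2+CJ$ is bounded above. This proves the claim, and so $\Theta\leqslant Ct$ for small $t$.

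Fix $t_1>0$ so small that this holds up to $t_1$ and $Ct_1\leqslant\frac12g_0J(c_1)$. At the point $(t_1,r_-(t_1))$ we then have
\begin{equation}\label{blow}
w\leqslant-\tfrac12g_0\,c^{-j}J(c)\qquad\text{if }c\leqslant c_1 .
\end{equation}
The right side tends to $-\infty$ as $c\to0$.

\subsection{Conclusion}
The density is $\rho=c^{1/\mu}$. Let $M(t)=\int_{r_*(t)}^{r_-(t)}\rho\,r^{d-1}dr$. No mass crosses the vacuum boundary, so $M'=-\rho c\,r_-^{d-1}\leqslant0$. Thus $M(t_1)\leqslant M(t_0)\leqslant Ct_0$.

By (iii), $c(t_1,\cdot)$ is Lipschitz, and it vanishes at $r_*(t_1)$. Let $c_2=c(t_1,r_-(t_1))$. Then $c\geqslant c_2/2$ on an interval of length at least $c_2/C$ to the left of $r_-(t_1)$. So $M(t_1)\geqslant c_2^{1+1/\mu}/C$, and $c_2\to0$ as $t_0\to0$. By \eqref{blow}, $w(t_1,\cdot)$ is unbounded. This contradicts (iii).

Finally, suppose that Theorem \ref{thm:exist} held for these data. The coordinates \eqref{coord} commute with $O(d)$, so the solution would be radial by Section \ref{sec:unique}. For small $t$ we have $tDu=-\omega\cdot n\geqslant\theta/2$, so every backward particle path meets $C_0$ at a positive time. Hence $S=0$. Properties (i)--(iii) would follow as in the proof of Corollary \ref{cor:vacuum}, which is impossible. This completes the proof of Theorem \ref{thm:sharp}. \qed

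\end{document}
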